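\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\renewcommand{\theass}{(\Alph{ass})}
\numberwithin{equation}{section}

\newcommand\la{\lambda}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\cK{{\mathcal K}}
\newcommand\cL{{\mathcal L}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\cV{{\mathcal V}}
\newcommand\cW{{\mathcal W}}
\newcommand\fa{{\mathfrak a}}
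\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\DD{{\mathbb D}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\renewcommand\d{{\rm d}}
\newcommand\e{{\rm e}}
\newcommand\ii{{\rm i}}
\newcommand\pth{\partial_\theta}
\newcommand\sess{\sigma_{\rm ess}}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\ran{ran}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[The continuous spectrum of toroidal magnetohydrodynamics]{Absolute continuity, asymptotic completeness and damping\\ for the continuous spectrum of\\ toroidal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the spectral type and the long-time dynamics of linearized compressible ideal magnetohydrodynamics at axisymmetric toroidal equilibria with nested flux surfaces. No restriction is imposed on the aspect ratio, the shape of the surfaces or the size of the pressure, and no profile needs to be monotone. For every real analytic equilibrium we prove that the force operator has no singular continuous spectrum, and that its absolutely continuous part is unitarily equivalent to that of a direct integral of ordinary differential operators on the flux surfaces. The equivalence is given by complete wave operators which contain an explicit logarithmic phase. Away from thresholds and eigenvalues, the normal displacement and the total pressure of each toroidal mode decay like $1/t$, and this rate is attained. For smooth equilibria the same results hold outside the threshold set, but singular continuous spectrum can occur on that set. The proofs treat the force operator as a matrix differential operator of mixed order which is singular at the magnetic axis.
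\end{abstract}

\maketitle

\section{Introduction}

Matrix differential operators of mixed order can have essential spectrum on a bounded domain. This effect has been studied for more than forty years, largely because it occurs for the force operator of ideal magnetohydrodynamics (MHD), see e.g.\ \cite{DG80}, \cite{Kako87}, \cite{ALMS94}, \cite{MNT02}, \cite{FMM04}. For ordinary differential operators, Ibrogimov, Siegl and Tretter \cite{IST16}, building on \cite{ILLT13}, described the essential spectrum in terms of the coefficients. It has a regular part, swept out by the eigenvalues of a matrix function $\Delta$, and a singular part, created by a singular end-point. Results of this type locate a set on the real line. The questions that made this set important in plasma physics go further, see \cite{Grad73}, \cite{TG73}, \cite{Lif89}. Is it absolutely continuous spectrum? Do the singular ``continuum modes'', together with the eigenfunctions, account for every motion of the plasma? Is the motion damped by phase mixing? Moreover, these questions are asked for a torus, where all poloidal harmonics are coupled and the problem does not reduce to ordinary differential equations.

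In this paper we answer them for axisymmetric toroidal equilibria with nested flux surfaces inside a perfectly conducting wall. Let $B$, $p$, $\rho$ be the magnetic field, the pressure and the density in a solid torus $\Omega$, let $\psi$ be the flux function and $\gamma>0$ the adiabatic index. Small displacements $\xi$ of the plasma obey $\partial_t^2\xi+H\xi=0$, where
\begin{equation}\label{force}
\begin{gathered}
\rho H\xi=\nabla\delta p_*-B\cdot\nabla Q-Q\cdot\nabla B,\\
Q=\curl(\xi\times B),\qquad \delta p_*=B\cdot Q-\gamma p\dv\xi-\xi\cdot\nabla p,
\end{gathered}
\end{equation}
and $\xi$ is tangent to $\partial\Omega$, see \cite{BFKK58}; here $\delta p_*$ is the perturbation of the total pressure. The self-adjoint operator $H$ is the orthogonal sum of operators $H_n$, $n\in\ZZ$, one for each toroidal mode number. Each flux surface, labelled by $r\in[0,1]$, carries a periodic $2\times2$ Sturm--Liouville operator $\Delta_n(r)$. It acts on tangential displacements and describes coupled Alfv\'en and slow waves. We write $\Delta_n$ for the direct integral of these operators. Our results, collected in Theorem \ref{thm:mhd} and the examples after it, are the following.

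\smallskip

1. The \emph{spectral type} of $H$ is determined. Outside a closed set $\cT_n$ of thresholds, which is read off from the eigenvalues of $\Delta_n(r)$, the eigenvalues of $H_n$ do not accumulate and a limiting absorption principle holds between them. If the equilibrium is real analytic, then $\cT_n$ is countable and
\[
\sigma_{\rm sc}(H)=\emptyset .
\]

2. The continuum modes are \emph{asymptotically complete}. In the analytic case, for every $\xi_0$ orthogonal to the eigenfunctions of $H_n$ there is a field $\eta$ tangent to the flux surfaces such that
\begin{equation}\label{intro.asy}
\big\|\e^{-\ii t\sqrt{H_n}}\xi_0-\e^{-\ii t\sqrt{\Delta_n}}\,t^{\ii\Theta_n}\eta\big\|_{L^2}\to0,\qquad t\to\infty .
\end{equation}
Here $\Theta_n$ is an explicit self-adjoint operator acting on each surface separately. The map $\xi_0\mapsto\eta$ is a unitary equivalence between the continuous parts of $H_n$ and $\Delta_n$. Thus, for large times, the flux surfaces oscillate independently of one another.

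3. \emph{Continuum damping} takes place at the rate $1/t$. For $H^1$-data with a smooth frequency cut-off avoiding thresholds and eigenvalues,
\[
\|\xi(t)\cdot\nabla\psi\|_{L^2}+\|\delta p_*(t)\|_{L^2}\le \frac C{1+|t|},
\]
while the $H^1$-norm of a non-zero solution of this kind grows at least linearly. The rate of decay cannot be improved.

4. \emph{Analyticity cannot be replaced by smoothness} in the statement $\sigma_{\rm sc}(H)=\emptyset$: there are $C^\infty$ equilibria with singular continuous spectrum.

\smallskip

The operators $\Delta_n(r)$ were found by Pao \cite{Pao75} and Goedbloed \cite{Goe75}, and their relation to the essential spectrum was studied by Kako \cite{Kako84} and Hameiri \cite{Ham85}. We do not claim the formula $\sess(H_n)=\bigcup_r\sigma(\Delta_n(r))$ as new. It appears here as a by-product of a localization result which covers the magnetic axis; note that in the model problem of \cite{DG80}, \cite{FMM04} the singularity does produce additional spectrum. As far as we know, all earlier rigorous work on absolute continuity or damping concerns equilibria depending on a single variable. Kako \cite{Kako85} studied the absolutely continuous spectrum in a flat torus, and Raikov \cite{Rai90}, \cite{Rai91} analysed the spectrum of slab and cylinder models. The rate $1/t$ was predicted by Tataronis and Grossmann \cite{TG73}, and damping was proved by Ren and Zhao \cite{RZ17} for monotone fields in a planar incompressible channel; for planar equilibria with shear flow see \cite{ZZZ18}, \cite{Li26}. The factor $t^{\ii\Theta_n}$ in \eqref{intro.asy} is the dynamical counterpart of an observation by Salat and Tataronis \cite{ST99}. They found, by formal expansion, that continuum modes in a torus without up-down symmetry have oscillatory rather than logarithmic singularities.

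Our tools are Mourre's commutator method \cite{Mou81}, \cite{ABG96}, Pearson's trace class theorem \cite{Pea78} and the propagation estimates of \cite{HSS99}. Conjugate operators built from the slopes of band functions are familiar from fibred operators \cite{GN98}, and Mourre's method has been applied to fluids in \cite{GNRS20}, \cite{CS20}. Logarithmic phases and pseudo-differential identification operators come from long-range quantum scattering \cite{Dol64}, \cite{IK85}. Three facts make these tools applicable to \eqref{force}. The total pressure and the normal displacement gain one derivative on the domain of $H_n$ (Lemma \ref{lem:dom}). At a non-threshold frequency, everything except the amplitudes on the resonant surfaces is compact, also at the axis (Proposition \ref{prop:loc}). Finally, the coupling between different surfaces has order $-1$ with a computable leading term (Lemma \ref{lem:normal}).

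We do not exclude embedded eigenvalues, and we give no decay rates at thresholds or uniformly in $n$.

Section \ref{sec:def} introduces a class of operator matrices containing all $H_n$. Section \ref{sec:loc} contains the localization result and the essential spectrum. In Section \ref{sec:mourre} we prove the limiting absorption principle, in Section \ref{sec:scat} asymptotic completeness, and in Section \ref{sec:decay} the decay estimates. In Section \ref{sec:mhd} we apply these results to \eqref{force} and give two examples.

\section{Singular matrix differential operators and associated surface operators}
\label{sec:def}

Let $\DD\subset\RR^2$ be the open unit disc with points $y=(r\cos\theta,r\sin\theta)$, $\theta\in\TT:=\RR/2\pi\ZZ$, so that $\pth=y_1\partial_2-y_2\partial_1$. For $u:\DD\to\CC^3$ and $q:\DD\to\CC$ we write $\dv u:=\partial_1u_1+\partial_2u_2$ and $\nabla q:=(\partial_1q,\partial_2q,0)^{\rm t}$. We consider the differential expressions
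\begin{alignat*}{2}
\cG&:=-\pth G_2\pth+G_1\pth-\pth G_1^*+G_0, &\qquad \ell&:=\ell_1\pth+\ell_0,\\
\Pi u&:=a\,(\dv u+\ell u), & Nu&:=y_1u_1+y_2u_2 .
\end{alignat*}
In the application, $\Pi u$ and $Nu$ are multiples of the total pressure perturbation and of the normal displacement.

\begin{ass}\label{ass:A}
The functions $W,G_0,G_1,G_2:\overline\DD\to\CC^{3\times3}$, $\ell_0,\ell_1:\overline\DD\to\CC^{1\times3}$ and $a:\overline\DD\to(0,\infty)$ are $C^\infty$. At every point, $W$ and $G_2$ are positive definite and $G_0$ is Hermitian.
\end{ass}

We denote unweighted $L^2$-products by $(\cdot,\cdot)$, and we let $\cH$ be the space $L^2(\DD)^3$ with the scalar product $(Wu,v)$. Let $\cV$ consist of all $u\in\cH$ whose extension by zero has $\pth u$ and $\dv u$ in $L^2(\RR^2)$, equipped with the graph norm. The condition on the divergence contains the boundary condition $Nu=0$ on $\partial\DD$. Dilations and convolutions with radial mollifiers commute with $\pth$, so $C_0^\infty(\DD)^3$ is dense in $\cV$. On $\cV$ we define the form
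\begin{equation}\label{form}
\fa[u,v]:=(a^{-1}\Pi u,\Pi v)+(\cG u,v),
\end{equation}
where one derivative $\pth$ in the last term is moved to $v$. Since $G_2>0$, there is $c_0>0$ such that $\fa[u,u]+c_0\|u\|_\cH^2$ is equivalent to $\|u\|_\cV^2$. Hence $\fa$ defines a semi-bounded self-adjoint operator $\cA$ in $\cH$. We write $E(\cdot)$ for its spectral measure, $\|\cdot\|_\cA$ for its graph norm, and $\cR:=(\cA+c_0)^{-1}$.

\begin{lemma}\label{lem:dom}
Let Assumption \ref{ass:A} hold. Then every $u\in\cD(\cA)$ satisfies
\begin{gather}
\|\pth^2u\|+\|\pth\dv u\|+\|\Pi u\|_{H^1(\DD)}+\|Nu\|_{H^1(\DD)}\le C\|u\|_\cA,\notag\\
W\cA u=-\nabla\Pi u+\ell^*\Pi u+\cG u .\label{cart}
\end{gather}
\end{lemma}

\begin{proof}
Testing with $C_0^\infty(\DD)^3$ gives \eqref{cart} in the sense of distributions. Let $o_s$ be the rotation by the angle $s$ in the first two coordinates, and put $O_su:=o_s^{-1}(u\circ o_s)$. Then $O_s$ is an isometry of $\cV$, it commutes with $\pth$, and $\dv O_su=(\dv u)\circ o_s$. Moreover, $\|O_sv-v\|\le C|s|\,\|v\|_\cV$. The coefficients are Lipschitz continuous, so for $v\in\cV$
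\[
|\fa[O_su-u,v]|\le|\fa[u,O_{-s}v-v]|+C|s|\,\|u\|_\cV\|v\|_\cV\le C|s|\,\|u\|_\cA\|v\|_\cV .
\]
The choice $v=O_su-u$ yields $\|O_su-u\|_\cV\le C|s|\,\|u\|_\cA$. Letting $s\to0$, we obtain the bounds for $\pth^2u$ and $\pth\dv u$, and hence a bound for $\pth\Pi u$. Now \eqref{cart} bounds $\nabla\Pi u$. Finally,
\[
\partial_1Nu=u_1+y_1\dv u-\pth u_2,\qquad \partial_2Nu=u_2+y_2\dv u+\pth u_1 .\qedhere
\]
\end{proof}

Next we separate the components normal and tangential to the circles $|y|=r$. Let $e_r=(\cos\theta,\sin\theta,0)^{\rm t}$. By the Gram--Schmidt process there are a column $f$ and a $3\times2$ matrix $T$, both smooth in $(r,\theta)\in[0,1]\times\TT$, such that
\[
(f,T)^*W(f,T)=I_3,\qquad T^*e_r=0,\qquad \alpha:=e_r^*f>0 .
\]
The formula $u=r^{-1/2}(f\,Xu+T\,Yu)$ defines a unitary map
\[
(X,Y):\cH\to L^2((0,1)\times\TT)\oplus\cK,\qquad \cK:=L^2((0,1)\times\TT)^2,
\]
with respect to the measure $\d r\,\d\theta$. Thus $Y^*$ embeds $\cK$ isometrically onto the tangential fields. We put
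\[
h:=a\alpha^2,\qquad \varpi u:=r^{1/2}\alpha\,\Pi u,\qquad
\begin{pmatrix}\cF&\cE\\ \cE^*&\Delta\end{pmatrix}:=(f,T)^*\,\cG\,(f,T).
\]
The divergence in polar coordinates shows that $\varpi=h(\partial_rX+\cC X+\cB Y)$. Here $\cB=\cB(r)$ and $\cC=\cC(r)$ are first order differential operators in $\theta$, with coefficients smooth on $(0,1]\times\TT$ and singular at $r=0$. Hence
\begin{equation}\label{form.polar}
\fa[u,u]=(h^{-1}\varpi u,\varpi u)+(\cF Xu,Xu)+2\Real(\cE Yu,Xu)+(\Delta Yu,Yu),
\end{equation}
and on $\cD(\cA)$ we have
\begin{align}
\partial_rX&=-\cB Y+h^{-1}\varpi-\cC X,\label{eqX}\\
\partial_r\varpi&=\cE Y+\cC^*\varpi+\cF X-X\cA,\label{eqP}\\
Y\cA&=\Delta Y+\cB^*\varpi+\cE^*X .\label{eqY}
\end{align}
For $\delta\in(0,1)$ let $H_\delta^{j,k}:=H^j((\delta,1),H^k(\TT))$. By Lemma \ref{lem:dom} and \eqref{eqX}, the maps
\begin{equation}\label{maps}
X:\cD(\cA)\to H_\delta^{1,1}\cap H_\delta^{0,2},\qquad
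\varpi:\cD(\cA)\to H_\delta^{1,0}\cap H_\delta^{0,1},\qquad
Y:\cD(\cA)\to H_\delta^{0,2}
\end{equation}
are bounded. In particular, $X$, $\pth X$ and $\varpi$ are compact from $\cD(\cA)$ to $H_\delta^{0,0}$.

We call $\Delta(r)$, $r\in[0,1]$, the \emph{surface operators}. They have order two, smooth coefficients on $[0,1]\times\TT$ and a positive definite leading coefficient. So each $\Delta(r)$ is self-adjoint on $H^2(\TT)^2$ and has compact resolvent. The symbol $\Delta$ also denotes their direct integral in $\cK$, and $E_\Delta(\cdot)$ denotes its spectral measure.

\begin{remark}
In the variable $r$, the operator $\cA$ has the structure considered in \cite{IST16}, with differential operators in $\theta$ as coefficients. In the notation used there, $p=h$, $b=\cB^*h$, $D=\Delta+\cB^*h\cB$, so that $\Delta=D-bp^{-1}b^*$.
\end{remark}

\section{Essential spectrum and localization at the resonant surfaces}
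\label{sec:loc}

Consider the closed sets
\[
\cS:=\{(r,\la)\in[0,1]\times\RR:\la\in\sigma(\Delta(r))\},\qquad \Sigma:=\bigcup_{r\in[0,1]}\sigma(\Delta(r)).
\]
We call $(r,\la)\in\cS$ \emph{regular} if $0<r<1$ and, near this point, $\cS$ is the graph of a $C^1$-function $\mu$ with $\mu'\ne0$. The eigenvalue $\mu(r)$ may be multiple. Its Riesz projection $P(r)$ is smooth in $r$, hence so is $\mu$, and differentiating $\Delta P=\mu P$ gives
\begin{equation}\label{FH}
P\Delta'P=\mu'P .
\end{equation}
The set of \emph{thresholds} is
\[
\cT:=\{\la\in\RR:\ (r,\la)\text{ is a non-regular point of }\cS\text{ for some }r\in[0,1]\}.
\]
It is closed, since the regular points are relatively open in $\cS$.

Let $\la_0\in\RR\setminus\cT$. By compactness, there is an open interval $I_0\ni\la_0$ with $\overline{I_0}\cap\cT=\emptyset$ and with the following property. The set $\cS\cap([0,1]\times\overline{I_0})$ is the graph of a function $\mu$ over a finite union $J\subset(0,1)$ of disjoint compact intervals, and $\mu$ maps each of them diffeomorphically onto $\overline{I_0}$. If $\la_0\notin\Sigma$, then $J=\emptyset$. We call a compact interval $I\subset I_0$ with $\la_0$ in its interior a \emph{window}, and we put $\cH_I:=\ran E(I)$. For each window we fix real functions $\chi,\chi_1\in C_0^\infty(I_0)$ with $\chi=1$ near $I$ and $\chi_1=1$ near $\supp\chi$. We regard them also as functions of $r$, by composing with $\mu$ on $J$ and extending by zero.

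\begin{proposition}\label{prop:loc}
Let Assumption \ref{ass:A} hold and let $I$ be a window. Then
\begin{enumerate}[label={\upshape(\roman*)}]
\item $(1-\chi P)Y:\cH_I\to H_\delta^{1,1}$ is bounded for every $\delta\in(0,1)$;
\item $1-Y^*\chi PY:\cH_I\to\cH$ is compact.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the classical integral formula for Sylvester's equation. Suppose that $LZ-Z\cA=K$ on $\cH_I$, and that $Q(\zeta)$ is holomorphic in a complex neighbourhood of $I$ with $Q(\zeta)(L-\zeta)=Q_0$ independent of $\zeta$. Then $Q(\zeta)K(\zeta-\cA)^{-1}=Q_0Z(\zeta-\cA)^{-1}+Q(\zeta)Z$. Integration around $I$ gives
\begin{equation}\label{sylv}
Q_0Z=\frac1{2\pi\ii}\oint Q(\zeta)K(\zeta-\cA)^{-1}\,\d\zeta\qquad\text{on }\cH_I .
\end{equation}

(i) By \eqref{eqY} and \eqref{maps}, the operator $K=\Delta Y-Y\cA$ is bounded from $\cH_I$ to $H_\delta^{1,-1}$. Take $Q_0=1-\chi P$ and $Q(\zeta)=(1-\chi P)(\Delta(r)-\zeta)^{-1}$. The only possible pole near $I$ is $\mu(r)$, and it is cancelled by the first factor. Hence $Q$ is holomorphic in $\zeta$ near $I$ and smooth in $r\in[0,1]$, with values in the bounded operators from $H^{-1}(\TT)^2$ to $H^1(\TT)^2$. Now (i) follows from \eqref{sylv}.

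(ii) Let $\kappa$ be a smooth radial cut-off function with $0\le\kappa\le1$, equal to $1$ near $0$ and supported in $|y|<\delta$, where $\delta$ is so small that $\kappa\chi=0$. Then
\[
1-Y^*\chi PY=\kappa+(1-\kappa)\big(X^*X+Y^*(1-\chi P)Y\big).
\]
The second summand is compact on $\cH_I$ by (i) and \eqref{maps}. It therefore suffices to show that $\kappa:\cH_I\to\cH$ is the sum of a compact operator and an operator of norm at most $C\delta$, with $C$ independent of $\delta$.

Let $\cL^{\pm1}$ be the spaces with norms $\|(1-\pth^2)^{\pm1/2}v\|_{L^2(\RR^2)}$, and let $\cG^0$ be the expression $\cG$ with the constant coefficients $G_j(0)$. By \eqref{cart},
\begin{equation}\label{frozen}
\cG^0(\kappa u)-W(0)\kappa\cA u=\nabla(\kappa\Pi u)+K_\delta u+M_\delta u,\qquad u\in\cH_I,
\end{equation}
where
\[
K_\delta u:=-(\nabla\kappa)\Pi u-\kappa\ell^*\Pi u,\qquad
M_\delta u:=(\cG^0-\cG)(\kappa u)+(W-W(0))\kappa\cA u .
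\]
As maps from $\cH_I$ to $\cL^{-1}$, the operator $K_\delta$ is compact by Lemma \ref{lem:dom}, and $\|M_\delta\|\le C\delta$ because $\kappa$ commutes with $\pth$.

The Fourier transform on $\RR^2$ commutes with $\pth$. Hence it preserves $\cL^{\pm1}$ and commutes with $\cG^0$. Let $\theta$ now be the polar angle of the Fourier variable $k$, evaluate $f$, $T$, $\alpha$ at $(0,\theta)$, and write
\[
\widehat{\kappa u}=f\,\widetilde Xu+T\,\widetilde Yu,\qquad\text{so that}\quad
\widetilde Xu=\frac{e_r^*\,\widehat{\kappa u}}{\alpha}=\frac{(\dv(\kappa u))^{\wedge}}{\ii\alpha|k|}.
\]
The map $\widetilde X:\cH_I\to\cL^1$ is compact. Indeed, for fixed $\delta$ its restriction to $|k|>k_0$ has norm $O(1/k_0)$ by Lemma \ref{lem:dom}. Its restriction to $|k|\le k_0$ is compact, since $u\mapsto\widehat{\kappa u}$ is bounded into $C^2$ on this disc.

We Fourier transform \eqref{frozen} and multiply by $T^*$. The gradient drops out since $T^*e_r=0$, and we obtain
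\[
\Delta(0)\widetilde Yu-\widetilde Y\cA u=T^*\big((K_\delta+M_\delta)u\big)^\wedge-\cE(0)^*\widetilde Xu .
\]
The window contains no eigenvalue of $\Delta(0)$. Hence \eqref{sylv} applies with $Q_0=1$ and $Q(\zeta)=(\Delta(0)-\zeta)^{-1}:\cL^{-1}\to\cL^1$. It shows that $\widetilde Y$ is compact up to an operator of norm at most $C\delta$, which proves (ii).
\end{proof}

As a first consequence, the singular part of the essential spectrum in the sense of \cite{IST16} is empty.

\begin{theorem}\label{thm:ess}
If Assumption \ref{ass:A} holds, then $\sess(\cA)=\Sigma$.
\end{theorem}

\begin{proof}
If $\la_0\notin\Sigma$, then $J=\emptyset$ and $\cH_I$ is finite-dimensional by Proposition \ref{prop:loc} (ii).

Conversely, let $r_0\in(0,1)$, $\Delta(r_0)e=\la e$ and $\|e\|=1$. Choose $\varphi\in C_0^\infty(\RR)$ with $\|\varphi'\|=1$, put $\varphi_\varepsilon(r)=\varepsilon^{1/2}\varphi((r-r_0)/\varepsilon)$, and define $u_\varepsilon$ by
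\[
Xu_\varepsilon=-\varphi_\varepsilon\cB(r_0)e,\qquad Yu_\varepsilon=\varphi_\varepsilon'e .
\]
Then $\|u_\varepsilon\|\to1$ and $u_\varepsilon\to0$ weakly. The functions $\varpi u_\varepsilon$, $(\Delta-\la)Yu_\varepsilon$ and $\pth^jXu_\varepsilon$, $j\le2$, are $O(\varepsilon)$ in $L^2$. An integration by parts in $r$ gives $(\cE Yu_\varepsilon,Xv)=O(\varepsilon)\|v\|_\cV$. So $\fa[u_\varepsilon,v]-\la(Wu_\varepsilon,v)=O(\varepsilon)\|v\|_\cV$ by \eqref{form.polar}. Taking $v\in\ran\cR$, we find $(1-(\la+c_0)\cR)u_\varepsilon\to0$, and thus $\la\in\sess(\cA)$. The cases $r_0=0,1$ follow from the continuity of the eigenvalues.
\end{proof}

\section{Absence of singular continuous spectrum}
\label{sec:mourre}

Fix a window $I$. Let $\nu:=\chi_1/\mu'\in C_0^\infty((0,1))$ and let $\Phi_s$ be the flow of the vector field $\nu\partial_r$. We define the self-adjoint operator
\[
\Lambda:=\ii\big(\nu\partial_r+\tfrac12\nu'\big),\qquad (\e^{\ii s\Lambda}Z)(\Phi_s(r),\theta)=\Phi_s'(r)^{-1/2}Z(r,\theta).
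\]
It acts in $\cH$ through the components $Z=Xu$ and $Z=Yu$, and on scalar functions $q\in L^2(\DD)$ through $Z=r^{1/2}q$. Its domain contains all functions of class $H^1(\DD)$.

\begin{proposition}\label{prop:mourre}
Let Assumption \ref{ass:A} hold. Then $\cR_s:=\e^{-\ii s\Lambda}\cR\e^{\ii s\Lambda}$ is a $C^\infty$-function of $s$ in the norm of operators from $\cH$ to $\cV$, and
\begin{equation}\label{mourre}
E(I)\,\ii[\cA,\Lambda]\,E(I)=E(I)+K\qquad\text{with $K$ compact}.
\end{equation}
\end{proposition}

\begin{proof}
The group $\e^{\ii s\Lambda}$ changes functions only on $J\times\TT$. There the norm of $\cV$ is equivalent to $\|Xu\|_{H^1}+\|Yu\|+\|\pth Yu\|$, so the group preserves $\cV$. Substitute $\Phi_s(r)$ for $r$ in the integrals \eqref{form.polar}. This shows that the form $\fa_s[u,u]:=\fa[\e^{\ii s\Lambda}u,\e^{\ii s\Lambda}u]$ arises from $\fa$ by evaluating all coefficients at $\Phi_s(r)$ and by replacing $\partial_r$ with $(\Phi_s')^{-1}\partial_r-\frac12(\Phi_s')^{-2}\Phi_s''$. Hence $\fa_s+c_0$ is a norm-smooth family of isomorphisms $\cV\to\cV^*$. Its inverse restricts to $\cR_s$ on $\cH$, which proves the first claim.

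The commutator $\ii[\cA,\Lambda]$ is the derivative of $\fa_s$ at $s=0$. Omitting the argument $u$, this derivative is
\begin{align*}
&(\nu h'h^{-2}\varpi,\varpi)+2\Real\big(-\nu'\partial_rX-\tfrac12\nu''X+\nu\cC'X+\nu\cB'Y,\ \varpi\big)\\
&\qquad+(\nu\cF'X,X)+2\Real(\nu\cE'Y,X)+(\nu\Delta'Y,Y),
\end{align*}
where primes denote $r$-derivatives of the coefficients. In each term but the last, the left factor is bounded on $\cH_I$ and the right factor is compact, by \eqref{maps}. In the last term we write $Y=\chi PY+(1-\chi P)Y$. Both summands are bounded from $\cH_I$ to $H_\delta^{0,2}$, and the second one is compact into $H_\delta^{0,0}$ by Proposition \ref{prop:loc} (i). So, up to compact forms, the commutator on $\cH_I$ equals
\[
(\nu\Delta'\chi PYu,\chi PYu)=\|\chi PYu\|^2,
\]
where we have used \eqref{FH}. By Proposition \ref{prop:loc} (ii), this differs from $\|u\|_\cH^2$ by a compact form.
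\end{proof}

\begin{theorem}\label{thm:lap}
Let Assumption \ref{ass:A} hold.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The eigenvalues of $\cA$ in $\RR\setminus\cT$ have finite multiplicity and do not accumulate in $\RR\setminus\cT$.
\item For $s>1/2$, the limits $(\cA-\la\mp\ii0)^{-1}$ exist in the norm of operators from $H^s(\DD)^3$ to its dual, locally uniformly in $\la\in\RR\setminus(\cT\cup\sigma_{\rm p}(\cA))$.
\item $\sigma_{\rm sc}(\cA)\subset\cT$. If $\cT$ is countable, then $\sigma_{\rm sc}(\cA)=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{proof}
Mourre's theorem, see \cite{Mou81}, \cite[Chapter 7]{ABG96}, states the following for a semi-bounded operator such that $s\mapsto\cR_s$ is $C^2$ and \eqref{mourre} holds. In the interior of $I$ there is no singular continuous spectrum, and each compact subset contains only finitely many eigenvalues, counted with multiplicity. Away from them, $\langle\Lambda\rangle^{-s}(\cA-\la\mp\ii\varepsilon)^{-1}\langle\Lambda\rangle^{-s}$ converges in norm as $\varepsilon\searrow0$, locally uniformly in $\la$, if $s>1/2$. Here $\langle x\rangle:=(1+x^2)^{1/2}$.

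By Proposition \ref{prop:mourre}, this applies to every window. By interpolation, $H^s(\DD)^3\subset\cD(\langle\Lambda\rangle^s)$ for $s\in[0,1]$. All claims follow, since a continuous measure vanishes on countable sets.
\end{proof}

\section{The structure of the absolutely continuous part}
\label{sec:scat}

From now on we study the wave equation $\partial_t^2u+\cA u=0$. We write $\sqrt\cA:=|\cA|^{1/2}$ and make the following assumption, which always holds in the application.

\begin{ass}\label{ass:B}
$\Delta(r)\ge0$ for all $r\in[0,1]$.
\end{ass}

Under this assumption $\Sigma\setminus\cT\subset(0,\infty)$, because $\mu'$ vanishes at an interior zero of $\mu\ge0$. Let $\cH_{\rm ac}$ be the absolutely continuous subspace of $\cA$, and put
\[
\cH_0:=E(\RR\setminus\cT)\cH_{\rm ac},\qquad \cK_0:=\ran E_\Delta(\RR\setminus\cT).
\]
For every regular point $(r,\la)\in\cS$ we define a Hermitian operator in $\ker(\Delta(r)-\la)$ by
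\begin{equation}\label{Theta}
\Theta(r,\la):=\frac1{\ii\mu'(r)}\,P(r)\big(\cB(r)^*\cE(r)-\cE(r)^*\cB(r)\big)P(r).
\end{equation}
Taking the orthogonal sum over $\la\notin\cT$ and the direct integral over $r$, we obtain a self-adjoint operator $\Theta$ in $\cK_0$ which commutes with $\Delta$. The comparison dynamics is
\[
U(t):=\e^{-\ii t\sqrt\Delta}\,|t|^{\ii\Theta},\qquad t\ne0 .
\]

\begin{theorem}\label{thm:scat}
Let Assumptions \ref{ass:A} and \ref{ass:B} hold. Then the wave operators
\[
\cW_\pm:=\slim_{t\to\pm\infty}\e^{\ii t\sqrt\cA}\,Y^*U(t)
\]
exist on $\cK_0$. They are unitary from $\cK_0$ onto $\cH_0$ and satisfy $\cA\cW_\pm=\cW_\pm\Delta$.

If $\cT$ is countable, then $\cH_0$ and $\cK_0$ are the orthogonal complements of the eigenvectors of $\cA$ and $\Delta$, respectively. In this case the multiplicity of the absolutely continuous spectrum of $\cA$ is $\sum_r\dim\ker(\Delta(r)-\la)<\infty$ for almost every $\la$.
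\end{theorem}

For the proof, fix a window $I$ with $\overline{I_0}\subset(0,\infty)$ and $J\ne\emptyset$. On each component of $J$ we use $x=\sqrt{\mu(r)}$ as the variable and choose a smooth orthonormal basis of $\ran P(r)$. This identifies $\ran E_\Delta(I_0)$ unitarily with
\[
L^2(\sqrt{I_0},\CC^m)\subset L^2(\RR,\CC^m),\qquad m=\sum_r\dim\ker(\Delta(r)-\la_0).
\]
Then $\Delta$ becomes multiplication by $x^2$, and $\Theta$ becomes multiplication by a smooth Hermitian matrix $\tau(x)$. We regard $\chi$, $\chi_1$ also as functions of $x$, and put $D_x:=-\ii\partial_x$. By \eqref{eqY}, the operator $S:=\chi PY:\cH\to L^2(\RR,\CC^m)$ satisfies
\begin{equation}\label{SZ}
S\cA-x^2S=Z:=\chi P(\cB^*\varpi+\cE^*X).
\end{equation}
By \eqref{maps}, $Z$ is bounded from $\cD(\cA)$ to $H^1(\RR,\CC^m)$, with values supported in $\supp\chi$. So $Z$ is compact into $L^2$, but one derivative is not enough for the trace class. The next lemma identifies its leading part.

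\begin{lemma}\label{lem:normal}
The operator $D_xZ-2x\tau S$ is bounded from $\cH_I$ to $H^1(\RR,\CC^m)$.
\end{lemma}

\begin{proof}
Choose $\delta$ with $J\subset(\delta,1)$. Since $\cA$ is bounded on $\cH_I$, the operator $X\cA$ maps $\cH_I$ boundedly to $H_\delta^{1,1}$. Hence \eqref{eqX}, \eqref{eqP}, \eqref{maps} and Proposition \ref{prop:loc} (i) show that
\[
\partial_rX+\cB\chi PY\qquad\text{and}\qquad\partial_r\varpi-\cE\chi PY
\]
are bounded from $\cH_I$ to $H_\delta^{1,-1}$. The components of $Zu$ are integrals over $\TT$ of $\varpi u$ and $Xu$ against smooth functions of $(r,\theta)$. When a derivative falls on these functions, the result is still in $H^1$. So, modulo operators that are bounded into $H^1$,
\[
\partial_rZ\equiv\chi P(\cB^*\cE-\cE^*\cB)\chi PY=\ii\mu'\Theta\chi^2PY\equiv\ii\mu'\Theta S .
\]
In the last step we used $S-\chi^2PY=\chi P(1-\chi P)Y$. The claim follows since $\partial_x=(2x/\mu')\partial_r$.
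\end{proof}

We remove this leading part by means of the pseudo-differential operator
\[
\Psi:=b(x,D_x),\qquad b(x,k):=\chi_1(x)\exp\big(-\ii\tau(x)\log\langle k\rangle\big).
\]
As $\tau$ is Hermitian, each $x$-derivative of $b$ costs at most a factor $1+\log\langle k\rangle$. So $b$ belongs to H\"ormander's class $S^0_{1,1/4}$, and we use the standard calculus for this class, see \cite[Section 18.1]{Hor85}. Let $\cJ:=\Psi S$, regarded as an operator from $\cH_I$ to $L^2(\sqrt{I_0},\CC^m)$.

\begin{lemma}\label{lem:J}
\begin{enumerate}[label={\upshape(\roman*)}]
\item $x\cJ-\cJ\sqrt\cA$ is of trace class.
\item $\cJ^*\cJ-1$ is compact in $\cH_I$.
\item Let $w=g(x^2)w$, where $g$ is continuous and supported in the interior of $I$. Then $\cJ^*\e^{-\ii tx}w-Y^*U(t)w\to0$ as $|t|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{SZ}, we have $x^2\cJ-\cJ\cA=[x^2,\Psi]S-\Psi Z$. We insert $Z=\langle D_x\rangle^{-2}(D_x^2Z+Z)$ and use Lemma \ref{lem:normal} and $S=\chi_1S$. Up to an operator bounded into $H^2$, this gives
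\[
x^2\cJ-\cJ\cA\equiv\big([x^2,\Psi]\chi_1-\Psi D_x\langle D_x\rangle^{-2}\,2x\tau\chi_1\big)S .
\]
The symbol of $[x^2,\Psi]$ is
\[
2\ii x\,\partial_kb+\partial_k^2b=2x\tau\,k\langle k\rangle^{-2}b+\partial_k^2b,
\]
and $b$ commutes with $\tau$. So the terms of order $-1$ in the bracket cancel, and the bracket has order $-7/4$. Therefore $x^2\cJ-\cJ\cA$ maps $\cH_I$ boundedly into the functions in $H^{7/4}$ supported in $\supp\chi_1$. The embedding of this space in $L^2$ has singular values $O(j^{-7/4})$, so $x^2\cJ-\cJ\cA$ is of trace class. The same then holds for
\[
x\cJ-\cJ\sqrt\cA=\frac1{2\pi\ii}\oint\sqrt\zeta\,(\zeta-x^2)^{-1}(x^2\cJ-\cJ\cA)(\zeta-\cA)^{-1}\,\d\zeta,
\]
where the contour surrounds $\overline{I_0}$ in the right half-plane.

(ii) The operator $\Psi^*\Psi-\chi_1^2$ has negative order. Hence $\cJ^*\cJ$ differs by a compact operator from $E(I)S^*SE(I)=E(I)(Y^*\chi PY)^2E(I)$. Now apply Proposition \ref{prop:loc} (ii).

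(iii) The operator $\chi_1(\Psi^*-b^*(x,D_x))$ is compact, and $\e^{-\ii tx}w\to0$ weakly. For $v\in C_0^\infty(\RR,\CC^m)$ we have
\[
b^*(x,D_x)(\e^{-\ii tx}v)=\frac{\e^{-\ii tx}\chi_1(x)}{\sqrt{2\pi}}\int_\RR\e^{\ii xk}\langle k-t\rangle^{\ii\tau(x)}\,\widehat v(k)\,\d k .
\]
Since $\langle k-t\rangle/|t|\to1$ for each $k$, dominated convergence shows that this equals $\chi_1\e^{-\ii tx}|t|^{\ii\tau}v+o(1)$ in $L^2$. By density, the same is true for $v=w$. Hence $\chi_1\Psi^*\e^{-\ii tx}w=U(t)w+o(1)$. In particular, $U(t)w\to0$ weakly, and
\[
\cJ^*\e^{-\ii tx}w=E(I)S^*U(t)w+o(1).
\]
By \eqref{SZ}, the operator $S(\cA-\zeta)^{-1}-(x^2-\zeta)^{-1}S$ is compact for non-real $\zeta$. By the Stone--Weierstrass theorem, so is $Sg(\cA)-g(x^2)S$, and likewise with $\overline g$ in place of $g$. Therefore
\[
Y^*U(t)w=S^*g(x^2)U(t)w=g(\cA)S^*U(t)w+o(1).
\]
This shows that $S^*U(t)w=Y^*U(t)w$ lies in $\cH_I$ up to $o(1)$, which proves (iii).
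\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scat}]
Pearson's theorem, see \cite{Pea78}, \cite[Section 6.2]{Yaf92}, states the following. If $H_1$, $H_2$ are self-adjoint, $\cJ$ is bounded and $H_2\cJ-\cJ H_1$ is of trace class, then $\e^{\ii tH_2}\cJ\e^{-\ii tH_1}$ has strong limits as $t\to\pm\infty$ on the absolutely continuous subspace of $H_1$. These limits intertwine $H_1$ and $H_2$. By Lemma \ref{lem:J} (i) and its adjoint, the limits
\[
\omega_\pm:=\slim_{t\to\pm\infty}\e^{\ii t\sqrt\cA}\cJ^*\e^{-\ii tx},\qquad
\widetilde\omega_\pm:=\slim_{t\to\pm\infty}\e^{\ii tx}\cJ\e^{-\ii t\sqrt\cA}
\]
exist on $\ran E_\Delta(I_0)$ and on $\cH_I\cap\cH_{\rm ac}$, respectively.

Let $w$ be as in Lemma \ref{lem:J} (iii). Then $\cW_\pm w$ exists and equals $\omega_\pm w\in\cH_I\cap\cH_{\rm ac}$. As the window varies, these $w$ span a dense subspace of $\cK_0$. Since $Y^*U(t)$ is isometric, $\cW_\pm$ exists on $\cK_0$ and is an intertwining isometry into $\cH_0$.

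Now let $u=g(\cA)u\in\cH_{\rm ac}$ with $g$ as in Lemma \ref{lem:J} (iii), and put $w:=\widetilde\omega_\pm u$. Then $w=g(x^2)w$ and $\cJ\e^{-\ii t\sqrt\cA}u=\e^{-\ii tx}w+o(1)$. We apply $\cJ^*$. Since $\e^{-\ii t\sqrt\cA}u\to0$ weakly, Lemma \ref{lem:J} (ii), (iii) yield
\[
\e^{-\ii t\sqrt\cA}u=Y^*U(t)w+o(1),\qquad t\to\pm\infty,
\]
that is, $u=\cW_\pm w$. By Theorem \ref{thm:ess}, these $u$ span a dense subspace of $\cH_0$, so $\ran\cW_\pm=\cH_0$.

Finally, if $\cT$ is countable, then $\ran E(\cT)$ and $\ran E_\Delta(\cT)$ are spanned by eigenvectors. The remaining claims follow from Theorem \ref{thm:lap} (iii) and from the representation of $\Delta$ on $\ran E_\Delta(I_0)$ as multiplication by $x^2$.
\end{proof}

\begin{remark}
The factor $|t|^{\ii\Theta}$ can be omitted only if $\Theta=0$. Indeed, suppose that the unmodified wave operator exists on $\cK_0$. Its value at $w$ lies in $\cH_0$, so it equals $\cW_\pm w'$ for some $w'$. Then $|t|^{\ii\Theta}w'\to w$, which forces $\Theta w=0$.
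\end{remark}

\section{Decay rates}
\label{sec:decay}

\begin{theorem}\label{thm:decay}
Let Assumptions \ref{ass:A} and \ref{ass:B} hold. Let $g\in C_0^\infty(\RR\setminus(\cT\cup\sigma_{\rm p}(\cA)))$, $u_0\in H^1(\DD)^3$, and $u(t):=\e^{-\ii t\sqrt\cA}g(\cA)u_0$.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\|\Pi u(t)\|+\|Nu(t)\|\le C_g\langle t\rangle^{-1}\|u_0\|_{H^1}$ for all $t\in\RR$.
\item If $u(0)\ne0$, then $\|u(t)\|_{H^1}\ge c\langle t\rangle$ with some $c>0$, where the norm is allowed to be infinite.
\item Suppose that $u(0)\ne0$, that $\supp g$ lies in a window, and that $\cB(r)$ is injective on $\ran P(r)$ for $r\in J$. Then $\liminf_{|t|\to\infty}|t|\,\|Nu(t)\|>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) By a partition of unity and Theorem \ref{thm:ess}, we may assume that $g$ is supported in an arbitrarily small neighbourhood of a point $\la_0\in\Sigma\setminus(\cT\cup\sigma_{\rm p}(\cA))$. Let $I\subset(0,\infty)$ be a window for $\la_0$. Choose a smooth non-decreasing function $\varphi$ which is constant near $\pm\infty$ and equals $\sqrt\la$ near $I$.

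We use the following result, see \cite[Theorem 1.1 and the remarks after it]{HSS99}. Let $L$, $\Lambda$ be self-adjoint, and suppose that all iterated commutators of $f(L)$ with $\Lambda$ are bounded for every $f\in C_0^\infty(\RR)$. If $\ii[L,\Lambda]\ge c>0$ on the spectral subspace of $L$ for an open interval, then
\[
\|\langle\Lambda\rangle^{-1}\e^{-\ii tL}f(L)\langle\Lambda\rangle^{-1}\|\le C\langle t\rangle^{-1}
\]
for every smooth $f$ with compact support in this interval.

For $L=\varphi(\cA)$, the commutators are bounded by Proposition \ref{prop:mourre} and the Helffer--Sj\"ostrand formula. The same formula and \eqref{mourre} give
\[
E(I)\,\ii[L,\Lambda]\,E(I)=\varphi'(\cA)E(I)+K'\qquad\text{with $K'$ compact}.
\]
As $\la_0$ is not an eigenvalue, $\|K'E(I')\|\to0$ when the interval $I'$ shrinks to $\la_0$. So the positivity condition holds near $\sqrt{\la_0}$, and
\begin{equation}\label{HSS}
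\|\langle\Lambda\rangle^{-1}\e^{-\ii t\sqrt\cA}g(\cA)u_0\|\le C_g\langle t\rangle^{-1}\|u_0\|_{H^1}
\end{equation}
for all smooth $g$ supported sufficiently close to $\la_0$.

Let $M$ be $\Pi$ or $N$. As in the proof of Proposition \ref{prop:mourre}, the operator $M_s:=\e^{-\ii s\Lambda}M\e^{\ii s\Lambda}:\cV\to L^2(\DD)$ is norm-smooth in $s$. By Lemma \ref{lem:dom}, $M\cR$ is bounded from $\cH$ to $H^1(\DD)$. Hence
\[
M\cR(\e^{\ii s\Lambda}-1)=\e^{\ii s\Lambda}(M_s\cR_s-M\cR)+(\e^{\ii s\Lambda}-1)M\cR=O(s)
\]
in norm. So $M\cR\Lambda$ is bounded, and $\|M\cR v\|\le C\|\langle\Lambda\rangle^{-1}v\|$. Now (i) follows from \eqref{HSS} with $(\la+c_0)g(\la)$ in place of $g(\la)$.

(ii) Choose a smooth $g_1\ge0$ with $g_1(\cA)u(0)\ne0$ whose support is so small that \eqref{HSS} holds for $g_1g$. The scalar product of $g_1(\cA)u(t)$ and $u(t)$ in $\cH$ is a positive constant. By \eqref{HSS}, it is at most $C\langle t\rangle^{-1}\|\langle\Lambda\rangle u(t)\|\le C\langle t\rangle^{-1}\|u(t)\|_{H^1}$.

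(iii) By Theorem \ref{thm:lap}, $u(t)\to0$ weakly in $\cH_I$. The operator $(1-\chi P)Y$ is bounded from $\cH_I$ into $H_\delta^{1,1}\cap H_\delta^{0,2}$, and hence compact into $H_\delta^{0,1}$. So \eqref{eqX} and \eqref{maps} give
\[
\Lambda Xu(t)=-\ii\nu\cB\chi PYu(t)+o(1).
\]
The injectivity of $\cB$ and Proposition \ref{prop:loc} (ii) then imply $\liminf\|\Lambda Xu(t)\|>0$.

On the other hand, write $u(t)=\cR v(t)$. Since $[\varphi(\cA),\Lambda]$ is bounded and $v(0)\in\cD(\Lambda)$, we have $\|\Lambda v(t)\|\le C\langle t\rangle$. As $[\Lambda,\cR]$ is bounded from $\cH$ to $\cV$, it follows that $\|\Lambda u(t)\|_\cV\le C\langle t\rangle$. The operator $\Lambda X$ is bounded on $\cV$, so $\|\Lambda^2Xu(t)\|=\|\Lambda X\Lambda u(t)\|\le C\langle t\rangle$. Therefore
\[
\|\Lambda Xu(t)\|^2\le\|Xu(t)\|_{L^2(J\times\TT)}\,\|\Lambda^2Xu(t)\|\le C\langle t\rangle\,\|Nu(t)\| .\qedhere
\]
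\end{proof}

\section{Application to axisymmetric toroidal plasma equilibria}
\label{sec:mhd}

Let $(R,\phi,Z)$ be cylindrical coordinates in $\RR^3$. Let $\Omega$ be a solid torus of revolution whose closed cross-section is a smoothly embedded disc in the half-plane $R>0$. When applied to fields on $\Omega$, the symbols $\nabla$ and $\dv$ have their usual three-dimensional meaning.

\begin{ass}\label{ass:C}
The functions $\psi,F,p,\rho\in C^\infty(\overline\Omega,\RR)$ do not depend on $\phi$, satisfy $p,\rho>0$, and
\[
B=\nabla\psi\times\nabla\phi+F\nabla\phi,\qquad \curl B\times B=\nabla p .
\]
The flux function $\psi$ is constant on $\partial\Omega$. It has exactly one critical point in the closed cross-section, and this point is non-degenerate.
\end{ass}

The force balance implies that $p$ is constant on the level sets of $\psi$, the flux surfaces, and that $\curl B$ is tangent to them. It can be written as $B\cdot\nabla B=\nabla p_*$ with the total pressure $p_*:=p+|B|^2/2$. We define $H$ as the Friedrichs extension in $L^2(\Omega,\rho\,\d x)^3$ of the expression \eqref{force} on smooth fields tangent to $\partial\Omega$; its symmetry and semi-boundedness follow from \eqref{energy}, \eqref{square} below. As $H$ commutes with rotations, $H=\bigoplus_{n\in\ZZ}H_n$, where $H_n$ acts on fields whose cylindrical components are proportional to $\e^{\ii n\phi}$.

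\subsubsection*{Reduction to the form \eqref{form}}
Let $D:=B\cdot\nabla$. For a vector field $\xi$ and a scalar function $d$ we put $Q_d:=D\xi-\xi\cdot\nabla B-Bd$, so that $Q=Q_{\dv\xi}$ in \eqref{force}. Differentiating the force balance in the direction $\xi$, we obtain
\begin{equation}\label{ident}
DQ_d+Q_d\cdot\nabla B=D(D\xi-Bd)-(\nabla^2p_*)\xi-d\,\nabla p_* .
\end{equation}
The operator $D$ is skew-symmetric in $L^2(\Omega)$. Hence the quadratic form of $H$ is $\int_\Omega w(\xi,\dv\xi)\,\d x$, where
\begin{equation}\label{energy}
w(\xi,d):=|D\xi-Bd|^2+\gamma p|d|^2+2\Real(\overline d\,\xi\cdot\nabla p_*)+\overline\xi\cdot(\nabla^2p_*)\xi .
\end{equation}
Let $d_\xi:=(B\cdot D\xi-\xi\cdot\nabla p_*)/(|B|^2+\gamma p)$. Completing the square in $d$, we find
\begin{equation}\label{square}
\begin{aligned}
w(\xi,d)&=(|B|^2+\gamma p)\,|d-d_\xi|^2+w(\xi,d_\xi),\\
\delta p_*&=-(|B|^2+\gamma p)(\dv\xi-d_\xi).
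\end{aligned}
\end{equation}
The part of $w(\xi,d_\xi)$ that is quadratic in $D\xi$ is
\[
|D\xi|^2-\frac{|B\cdot D\xi|^2}{|B|^2+\gamma p}\ge\frac{\gamma p}{|B|^2+\gamma p}\,|D\xi|^2 .
\]

By the Morse lemma, continued along a gradient-like flow, the cross-section has smooth coordinates $y\in\overline\DD$ in which $\psi=\psi_0+\psi_1|y|^2$ with constants $\psi_0$ and $\psi_1\ne0$. If $j(y)\,\d y\,\d\phi$ is the volume element, then $B=\pm2\psi_1j^{-1}\pth+FR^{-2}\partial_\phi$. We write
\[
\xi=\e^{\ii n\phi}(u_1\partial_{y_1}+u_2\partial_{y_2}+u_3\partial_\phi).
\]
Up to the factor $\e^{\ii n\phi}$ and smooth terms of order zero, $\dv\xi$ equals $\dv u$ and $D\xi$ has the components $\pm2\psi_1j^{-1}\pth u$. So, by \eqref{square}, $H_n$ is an operator $\cA$ satisfying Assumption \ref{ass:A}, with
\[
a=j\,(|B|^2+\gamma p),\qquad \e^{\ii n\phi}\,\Pi u=-j\,\delta p_*,\qquad 2\psi_1\e^{\ii n\phi}Nu=\xi\cdot\nabla\psi .
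\]
We attach the index $n$ to the corresponding objects $\Delta$, $\Sigma$, $\cT$, $\Theta$, $\cW_\pm$.

\subsubsection*{The surface operators and their thresholds}
On the flux surface $\Gamma_r:=\{|y|=r\}$, $r>0$, the measure $j\,\d\theta\,\d\phi$ is a constant multiple of $\d m:=\d S/|\nabla\psi|$, and $D$ is skew-symmetric with respect to it.

\begin{lemma}\label{lem:surf}
Let Assumption \ref{ass:C} hold. For $r\in(0,1]$, the operator $\Delta_n(r)$ is unitarily equivalent to the operator with the Rayleigh quotient
\begin{equation}\label{rayleigh}
\int_{\Gamma_r}\Big(|Q_0|^2-\frac{|B\cdot Q_0|^2}{|B|^2+\gamma p}\Big)\d m\ \Big/\int_{\Gamma_r}\rho\,|\xi|^2\,\d m,\qquad Q_0=B\cdot\nabla\xi-\xi\cdot\nabla B,
\end{equation}
on fields $\xi$ tangent to $\Gamma_r$ with mode number $n$. In particular, Assumption \ref{ass:B} holds. If $\psi$, $F$, $p$, $\rho$ are real analytic in $\Omega$, then $\cT_n$ is countable.
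\end{lemma}

\begin{proof}
By definition, the form of $\Delta_n(r)$ is $\int_{\Gamma_r}\min_dw(\xi,d)\,\d m$. If $\xi$ is tangent to $\Gamma_r$, then so is $Q_d$. The triple product of $\curl B$, $Q_d$, $\overline\xi$ therefore vanishes, which means that $\overline\xi\cdot(Q_d\cdot\nabla B)=Q_d\cdot(\overline\xi\cdot\nabla B)$. Multiplying \eqref{ident} by $-\overline\xi$ and integrating, we get
\[
\int_{\Gamma_r}Q_d\cdot\overline{Q_0}\,\d m=\int_{\Gamma_r}\big((D\xi-Bd)\cdot D\overline\xi+\overline\xi\cdot(\nabla^2p_*)\xi+d\,\overline\xi\cdot\nabla p_*\big)\,\d m .
\]
Since $\xi\cdot\nabla p=0$, we have $B\cdot Q_d=B\cdot(D\xi-Bd)-\xi\cdot\nabla p_*$. Subtracting $\overline d$ times this identity under the integrals gives
\[
\int_{\Gamma_r}\big(|Q_d|^2+\gamma p|d|^2\big)\,\d m=\int_{\Gamma_r}w(\xi,d)\,\d m .
\]
Minimizing over $d$ proves \eqref{rayleigh} and $\Delta_n(r)\ge0$. The inequality extends to $r=0$ by continuity.

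In the analytic case, let $(r_0,\la_0)\in\cS$ with $0<r_0<1$. The quotient \eqref{rayleigh} does not depend on the coordinates. So we may use analytic coordinates and frames near $\Gamma_{r_0}$, and we obtain a self-adjoint analytic family with compact resolvent. By Rellich's theorem, see \cite[Section VII.3]{Kato}, near $(r_0,\la_0)$ the set $\cS$ is the union of finitely many distinct analytic graphs through this point. In a smaller neighbourhood they meet only at $r_0$, and each of them is either constant or has non-zero slope for $r\ne r_0$. So all non-regular points in this neighbourhood have $\la=\la_0$. Countably many such neighbourhoods cover $\cS\cap\{0<r<1\}$, and the spectra of $\Delta_n(0)$ and $\Delta_n(1)$ are countable.
\end{proof}

\subsubsection*{Spectrum and dynamics}
In the following theorem we identify $\cK$ with the tangential fields by means of $Y^*$, and symbols without the index $n$ denote orthogonal sums over $n$.

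\begin{theorem}\label{thm:mhd}
Let Assumption \ref{ass:C} hold. Then, for every $n\in\ZZ$, we have $\sess(H_n)=\Sigma_n\subset[0,\infty)$, and Theorems \ref{thm:lap}, \ref{thm:scat} and \ref{thm:decay} apply to $H_n$. In particular, for $g\in C_0^\infty(\RR\setminus(\cT_n\cup\sigma_{\rm p}(H_n)))$ and $\xi(t)=\e^{-\ii t\sqrt{H_n}}g(H_n)\xi_0$,
\[
\|\xi(t)\cdot\nabla\psi\|_{L^2(\Omega)}+\|\delta p_*(t)\|_{L^2(\Omega)}\le C_{n,g}\langle t\rangle^{-1}\|\xi_0\|_{H^1(\Omega)} .
\]
If, in addition, $\psi$, $F$, $p$, $\rho$ are real analytic in $\Omega$, then the following hold.
\begin{enumerate}[label={\upshape(\roman*)}]
\item The operator $H$ has no singular continuous spectrum.
\item The wave operators $\cW_{n,\pm}$ are unitary equivalences between the continuous parts of $\Delta_n$ and $H_n$. The set $\sigma_{\rm ac}(H_n)$ is the closure of the union of the ranges of the non-constant analytic eigenvalue branches of \eqref{rayleigh}.
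\item Let $\xi_0$ in the form domain of $H$ and $\xi_1\in L^2(\Omega)^3$ be orthogonal to all eigenfunctions of $H$. Then the solution of $\partial_t^2\xi+H\xi=0$ with $\xi(0)=\xi_0$, $\partial_t\xi(0)=\xi_1$ satisfies, in $L^2(\Omega)$ as $t\to\infty$,
\[
\partial_t\xi(t)=\sum_\pm\e^{\mp\ii t\sqrt\Delta}\,t^{\ii\Theta}\eta_\pm+o(1),\qquad
\eta_\pm:=\tfrac12\cW_\pm^{-1}\big(\xi_1\mp\ii\sqrt H\xi_0\big).
\]
In particular, the normal velocity $\partial_t\xi\cdot\nabla\psi$ tends to zero in $L^2(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assumptions \ref{ass:A} and \ref{ass:B} were verified above, and this proves the first part. In the analytic case $\cT_n$ is countable by Lemma \ref{lem:surf}. So (i) and (ii) follow from Theorems \ref{thm:lap} and \ref{thm:scat}. For (iii), note that $H\ge0$ on its continuous subspace, so that
\[
\partial_t\xi(t)=\tfrac12\sum_\pm\e^{\mp\ii t\sqrt H}\big(\xi_1\mp\ii\sqrt H\xi_0\big).
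\]
Strong convergence of isometries passes to orthogonal sums, and so Theorem \ref{thm:scat} gives the claim.
\end{proof}

\begin{remark}
The phase can be expressed in physical terms. Let $\mu$ be a simple regular branch of \eqref{rayleigh}, with an eigenfunction $\xi$ normalized by $\int\rho|\xi|^2\d m=1$, and put $\widetilde Q:=Q_{d_\xi}$. By \eqref{ident}, the expression $\cG$ corresponds to $\xi\mapsto-D\widetilde Q-\widetilde Q\cdot\nabla B$. Since $B$ and $\widetilde Q$ are tangential, the scalar product of this vector with $\nabla\psi$ is $2B\cdot(\nabla^2\psi)\widetilde Q$. Thus \eqref{Theta} becomes
\[
\Theta=\frac4{\d\mu/\d\psi}\,\Imag\int_{\Gamma_r}\frac{B\cdot(\nabla^2\psi)\widetilde Q}{|\nabla\psi|^2}\ \overline{(\dv\xi-d_\xi)}\ \d m .
\]
If $\psi$ and $\rho$ are even in $Z$, then the rotation $(\phi,Z)\mapsto(-\phi,-Z)$ followed by complex conjugation preserves the eigenspace and conjugates the integral. So in this case $\Theta=0$ on simple branches. This agrees with \cite{ST99}, where oscillatory singularities are found formally when this symmetry is absent. We do not compute $\Theta$ for a particular asymmetric equilibrium.
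\end{remark}

\subsection*{Example A: the rate $1/t$ is attained}
Consider the Solov'ev equilibrium
\[
\psi=R^2(1-R^2-Z^2),\qquad p=10\psi,\qquad F={\rm const},\qquad \Omega=\{\psi>1/8\},
\]
with the density $\rho=\e^{s\psi}$, $s\in\RR$. The force balance holds because $(\partial_R^2-R^{-1}\partial_R+\partial_Z^2)\psi=-10R^2$. The only critical point, $(R,Z)=(2^{-1/2},0)$, is non-degenerate. So all of Theorem \ref{thm:mhd} applies. The parameter $s$ multiplies each branch by $\e^{-s\psi}$. Hence, for all but countably many $s$, no positive branch is constant and $\sigma_{\rm ac}(H_n)\supset\Sigma_n\setminus\{0\}$ for every $n$.

Now let $F=0$. Then \eqref{rayleigh} splits into an Alfv\'en part, $\xi=\zeta\partial_\phi$, and a slow part, $\xi=\zeta B$, with scalar $\zeta$. The integrands in the numerator are
\[
R^2|D\zeta|^2\qquad\text{and}\qquad\frac{\gamma p|B|^2}{|B|^2+\gamma p}\,|D\zeta|^2,
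\]
respectively. The function $\dv\xi-d_\xi$, which is a non-vanishing multiple of $\cB Y u$, equals $\ii n\zeta$ for the first part and $\gamma pD\zeta/(|B|^2+\gamma p)$ for the second. So, for $n\ne0$, the operator $\cB$ is injective on the eigenspaces of either part with positive eigenvalue.

The positive slow eigenvalues increase strictly with $\gamma$, while the Alfv\'en eigenvalues do not depend on $\gamma$. So, for all but countably many $\gamma$, the two parts have no common positive eigenvalue at any rational $r\in(0,1)$, and hence none at a regular point. For such $\gamma$ and $n\ne0$, Theorem \ref{thm:decay} (iii) applies in every window, and $\|\xi(t)\cdot\nabla\psi\|$ is exactly of order $1/t$.

\subsection*{Example B: singular continuous spectrum}
Take the equilibrium of Example A with $F=0$, but with a smooth density $\rho=\rho(r)$ to be chosen, and let $n=0$. The reflection $\phi\mapsto-\phi$ commutes with $H_0$, so the fields $\xi=\zeta(R,Z)\partial_\phi$ form a reducing subspace. On it, $X$ and $\varpi$ vanish. By \eqref{form.polar}, $H_0$ coincides there with the Alfv\'en part of $\Delta_0$.

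Let $\mu_1>0$ be an analytic Alfv\'en branch for $\rho=1$ on a compact interval $J_1\subset(0,1)$. Choose a Cantor set $K\subset J_1$ of positive measure and a smooth function $\mu>0$ on $J_1$ such that $\mu'\ge0$ vanishes exactly on $K$. Let $\rho>0$ be smooth, constant near $r=0$, and equal to $\mu_1/\mu$ on $J_1$. Then Assumption \ref{ass:C} holds and $\mu$ is an Alfv\'en branch. So multiplication by $\mu$ in $L^2(K)$ is unitarily equivalent to a part of $H$. This part has no eigenvalues because $\mu$ is strictly increasing, and its spectrum lies in $\mu(K)$, which is a null set by Sard's theorem. Hence $\sigma_{\rm sc}(H)\ne\emptyset$.

\end{document}
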